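\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Oo}{\mathcal O}
\newcommand{\F}{\mathbf F}
\newcommand{\Q}{\mathbf Q}
\newcommand{\T}{\mathbf T}
\newcommand{\A}{\mathbf A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fw}{\mathfrak w}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fd}{\mathfrak d}
\newcommand{\rb}{\overline\rho}
\newcommand{\en}{\mathrm{end}}
\newcommand{\cu}{\mathrm{cusp}}
\newcommand{\nw}{\mathrm{new}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
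\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[On endoscopic congruences]{On endoscopic congruences, Selmer groups and an integral multiplicity formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rho_1$ and $\rho_2$ be polarized automorphic $p$-adic Galois representations of arbitrary dimensions. The crystalline deformation ring of $\rb_1\oplus\rb_2$ has a natural grading $R=R^+\oplus R^-$. We prove that the corresponding module of automorphic forms on a definite unitary group is isomorphic to $R^+$ or to $R^-$, according to the sign in Arthur's multiplicity formula. We impose conditions on $p$ and on the residual representation, but none on Selmer groups or $L$-values. We deduce that the index of the endoscopic ideal in the cuspidal Hecke algebra equals the order of the Bloch--Kato Selmer group of $\Hom(\rho_2,\rho_1)$. We also obtain integral $R=T$ theorems in which the numerical hypotheses of Berger and Klosin are no longer needed.
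\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a CM or totally real field. Fix a large $p$-adic field $E$, with valuation ring $\Oo$, uniformizer $\varpi$ and residue field $\F$. Let $\Pi_1$, $\Pi_2$ be conjugate self-dual cuspidal representations of $\GL_{n_1}(\A_F)$, $\GL_{n_2}(\A_F)$ whose isobaric sum is regular algebraic on $\GL_n$, where $n=n_1+n_2$. Write $\rho_1\oplus\rho_2$ for the Galois representation of this sum and
$$\rb=\rb_1\oplus\rb_2:G_F\to\GL_n(\F)$$
for its reduction. Let $\T^{\cu}$ be the Hecke algebra of the conjugate self-dual cuspidal representations of $\GL_n(\A_F)$ with the same weight, level and residual representation. Let $J\subset\T^{\cu}$ be the ideal defined by the Hecke eigenvalues of $\Pi_1\boxplus\Pi_2$. It is the endoscopic analogue of the Eisenstein ideal.

Berger and Klosin \cite{BK} proved an $R=T$ theorem for a non-split extension of $\rb_2$ by $\rb_1$. They assume that the residual Selmer group is one-dimensional, that the deformation rings of $\rb_1$ and $\rb_2$ are both $\Oo$, and that
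\begin{equation}\label{ineq}
\#H^1_\Sigma\big(F,\Hom(\rho_2,\rho_1)\otimes E/\Oo\big)\ \le\ \#\,\T^{\cu}/J .
\end{equation}
They proposed to obtain \eqref{ineq} by comparing both sides with an $L$-value. This requires a case of the Bloch--Kato conjecture as well as a construction of congruences.

In this article we show directly that \eqref{ineq} is an equality, and we dispense with their other two assumptions. We work under Assumption \ref{main}, which asks that $p$ be in the Fontaine--Laffaille range and that $\rb$ be locally unobstructed away from $p$ and have large image. Conjugation by $\diag(1_{n_1},-1_{n_2})$ splits the polarized crystalline deformation ring of $\rb$ as $R=R^+\oplus R^-$. We prove the following.
\begin{itemize}
\item Suppose $F$ satisfies the usual condition $(*)$ of section \ref{known}. Let $M$ be the module of $\Oo$-valued automorphic forms on the definite unitary group in $n$ variables, localized at $\rb$. Put $\eta=+$ if $\Pi_1\boxplus\Pi_2$ occurs in $M$, and $\eta=-$ otherwise. Then
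$$M\cong R^{\eta}$$
as Hecke modules (Theorem \ref{mult}). So the mod $p$ multiplicity is one if $\eta=+$, and is the dimension of the residual Selmer group if $\eta=-$.
\item For every $F$, the ring $R$ is a reduced finite flat complete intersection, and $R^+$ is the Hecke algebra of all the representations lifting $\rb$, cuspidal or not (Theorem \ref{RT}).
\item For every $F$, the Selmer group in \eqref{ineq} is finite and \eqref{ineq} is an equality, whether or not this group is cyclic (Theorem \ref{cong}). In particular a non-zero Selmer class forces a congruence with a cusp form of the same weight and level.
\item The deformation ring of \cite{BK} is $\T^{\cu}$ exactly when the residual Selmer group is one-dimensional (Theorem \ref{nonsplit}).
\end{itemize}
The first statement is an integral form of Arthur's multiplicity formula. It has the shape suggested by the conjectures of Emerton and Zhu, which describe automorphic forms by coherent sheaves on stacks of Galois representations (see \cite{Zhu}).

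The proof has two new ingredients. Taylor--Wiles places do not kill the off-diagonal part of the dual Selmer group, so the patched deformation ring is singular and has two components. We choose these places so that they kill the dual Selmer group of a larger module, built from the adjoint of a first-order deformation. This makes the remaining relations generic: they are the entries of $Bb$, for a matrix $B$ and a vector $b$ of independent variables (section \ref{aux}). We must then show that the patched module lives on both components and is glued along their intersection. For this we add one level-raising place and use the Petersson pairing. Each unwanted possibility would force some odd integer to be even (section \ref{crit}). Ihara's lemma is not used.

Let us compare this with earlier work. Ribet's method \cite{Rib} produces Selmer classes from congruences. It was developed for unitary groups in \cite{BC} and for Yoshida lifts in \cite{AK,BDS,HP}, and Theorem \ref{cong} contains its converse. For $n=2$ our setting is essentially that of congruences with CM forms, for which see \cite{HT}. Integral $R=T$ theorems for residually reducible representations have been proved mainly in dimension two, for example in \cite{SW97,Cal,WWE,Ak}. Modularity theorems in dimension two are due to Skinner--Wiles \cite{SW99}, Pan \cite{Pan}, Thorne \cite{Th26} and Dotto--Thorne \cite{DT}. The last of these also chooses Taylor--Wiles places so as to control the reducible locus. In higher dimension Thorne \cite{Th15} and Allen--Newton--Thorne \cite{ANT} prove automorphy of ordinary representations that are Steinberg at some place, given a congruent cusp form. They do not determine the Hecke algebra or its module integrally. We take the grading of $R$ from their work. Patching of modules goes back to Diamond \cite{Di}. The idea of identifying a self-dual patched module inside a class group is due to Manning \cite{Man}, who worked over a normal domain.

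We treat only two constituents, both polarized. Thus the example of \cite{BK} concerning Bianchi modular forms is not covered, and we prove nothing about $L$-values. Their other example, that of Yoshida lifts, is taken up in section \ref{yoshida}.

\section{Setup for the deformation problem}

\subsection{Main assumptions}
Let $F^+$ be the maximal totally real subfield of $F$, let $c\in G_{F^+}$ be a complex conjugation and let $\epsilon$ be the cyclotomic character. Fix $\overline\Q_p\cong\mathbf C$. We call a representation $\Pi$ of $\GL_n(\A_F)$ \emph{polarized} if it is regular algebraic and is an isobaric sum of conjugate self-dual cuspidal representations. Its local components are generic. It has a semisimple Galois representation $\rho_\Pi$, which corresponds to $\Pi_v|\det|^{(1-n)/2}$ at every finite place $v$ (\cite[Theorem 2.1.1]{BLGGT}, \cite{Ca1,Ca2}). By strong multiplicity one $\rho_\Pi$ determines $\Pi$.

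A \emph{polarization} of a representation $\rho$ of $G_F$ is a perfect symmetric pairing with
$$\langle\rho(g)x,\rho(cgc)x'\rangle=\epsilon(g)^{1-n}\langle x,x'\rangle .$$
The part of $\rho_\Pi$ attached to a cuspidal summand of $\Pi$ has a polarization \cite{BCsign}.

Fix a polarized $\Pi_1\boxplus\Pi_2$ with $\Pi_i$ cuspidal, and write $\rho_1\oplus\rho_2$ for its Galois representation, with $\rho_i$ valued in $\GL_{n_i}(\Oo)$. Let $\Sigma$ be a $c$-stable finite set of finite places of $F$, containing the places above $p$ and those where some $\Pi_i$ ramifies. We take $\F$ large enough to contain all the eigenvalues that occur, and to split the modules considered in section \ref{aux}.

\begin{assumption}\label{main}
Throughout we assume the following.
\begin{enumerate}
\item The prime $p>2n$ is unramified in $F$, the $\Pi_i$ are unramified above $p$, and all Hodge--Tate weights of $\rho_1\oplus\rho_2$ lie in one interval of length $p-2$.
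\item $\Hom_{G_{F_v}}(\rb,\rb(1))=0$ for $v\in\Sigma$, $v\nmid p$.
\item $\Hom(\rb_2,\rb_1)$ is absolutely irreducible, and the extension of $F$ cut out by $\ad\rb$ does not contain $\zeta_p$.
\item $\End_\F(\rb_1)\oplus\End_\F(\rb_2)$ is spanned by the eigenprojections attached to simple eigenvalues of the matrices $\rb(\sigma)$, $\sigma\in G_{F(\zeta_p)}$.
\item For some $\sigma_0\in G_F$ the matrix $\rb(\sigma_0)$ has simple eigenvalues $\alpha,\alpha'$, one from each summand, with $\alpha/\alpha'=\overline\epsilon(\sigma_0)\neq\pm1$.
\end{enumerate}
\end{assumption}

Conditions (3)--(5) concern only the image of $\rb\oplus\overline\epsilon$; examples are given in section \ref{yoshida}. By (4), the $\rb_i$ are absolutely irreducible and non-isomorphic on $G_{F(\zeta_p)}$.

\subsection{Definitions}
A Galois module of finite order is called \emph{crystalline} if, at each place above $p$, it is a subquotient of a crystalline representation with weights in the smallest interval containing those of $\rho_1\oplus\rho_2$. Up to a Tate twist this is the Fontaine--Laffaille condition. Crystalline lifts of $\rb_i$ have the same Hodge--Tate weights as $\rho_i$.

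Give $\rb$ the orthogonal sum of the polarizations of the $\rb_i$. Its endomorphisms are self-adjoint, so as a polarized representation it has no infinitesimal automorphisms. Hence its polarized crystalline deformations unramified outside $\Sigma$ have a universal ring $R$. Conjugation by $s=\diag(1_{n_1},-1_{n_2})$ is an involution of $R$. We write $R=R^+\oplus R^-$ for the eigenspaces and call their elements \emph{even} and \emph{odd}. As $p\ne2$, the universal deformation has a representative with even diagonal blocks and odd off-diagonal blocks, and we always use such a one.

Put
$$I=R^-\cdot R^-\subset R^+,\qquad R^{\en}=R^+/I=R/R^-R,\qquad \cX=R^-/IR^- .$$
The ring $R^{\en}$ classifies pairs of polarized crystalline deformations of $\rb_1$ and $\rb_2$. Let $x_0:R^{\en}\to\Oo$ be the point $(\rho_1,\rho_2)$.

\begin{lemma}\label{points}
Let $\rho:G_F\to\GL_n(\overline\Q_p)$ be semisimple, with $\rho^c\cong\rho^\vee\epsilon^{1-n}$ and with semisimplified reduction $\rb$. Then $\rho$ has a lattice which is a polarized deformation of $\rb$. If $\rho$ is reducible, every such lattice is an orthogonal sum of deformations of $\rb_1$ and $\rb_2$.
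\end{lemma}

\begin{proof}
The two residual constituents are distinct and conjugate self-dual. So each irreducible summand of $\rho$ is conjugate self-dual, and carries a symmetric or alternating pairing. After extending scalars it has a self-dual stable lattice (cf.\ \cite[Lemma 2.1.5]{CHT}). A simple submodule of the reduction is non-degenerate, since otherwise it would occur twice as a constituent. So the reduction is an orthogonal sum of some of the $\rb_i$, and the pairing is symmetric. This proves the first claim. If $\rho$ is reducible, the intersections of a lattice with the two summands reduce to $\rb_1$ and $\rb_2$, so they span the lattice.
\end{proof}

The same non-degeneracy argument shows that the representation attached to a $\overline\Q_p$-point of $R$ is semisimple. It is therefore reducible exactly when the point factors through $R^{\en}$.

Let $\cA$ be the set of polarized $\Pi$ which have the same infinitesimal character as $\Pi_1\boxplus\Pi_2$, are unramified above $p$ and outside $\Sigma$, and satisfy $\rb_\Pi^{\rm ss}\cong\rb$. Let $\T\subset\prod_{\Pi\in\cA}\overline\Q_p$ be the $\Oo$-algebra generated by the Hecke operators outside $\Sigma$. Let $\T^{\cu}$ be its projection to the cuspidal $\Pi$ (the zero ring if there are none). Let $J\subset\T^{\cu}$ be the image of the kernel of the character of $\T$ given by $\Pi_1\boxplus\Pi_2$.

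By Assumption \ref{main}(2), the lifting ring of $\rb$ at $v\in\Sigma$, $v\nmid p$, is formally smooth. So all lifts to characteristic zero have the same conductor at $v$, by \cite[Lemma 1.3.4]{BLGGT}. In particular all $\Pi\in\cA$ have the same level.

\subsection{Selmer groups}
As in \cite{BK}, $H^1_\Sigma$ denotes the group of extension classes which are crystalline and unramified outside $\Sigma$. Let $(\rho_1^u,\rho_2^u)$ be the universal pair over $R^{\en}$. For an $R^{\en}$-module $N$ of finite length we have
\begin{equation}\label{X}
\Hom_{R^{\en}}(\cX,N)=H^1_\Sigma\big(F,\Hom(\rho_2^u,\rho_1^u)\otimes N\big).
\end{equation}
Indeed, the left side classifies graded maps $R\to R^{\en}\oplus N$ lifting the projection, with $N$ odd of square zero. Such a deformation is given by two off-diagonal cocycles, and the polarization determines the lower one from the upper one. In particular the minimal number of generators of the $R^+$-module $R^-$ is
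$$r:=\dim_\F H^1_\Sigma\big(F,\Hom(\rb_2,\rb_1)\big).$$
Put $W=\Hom(\rho_2,\rho_1)\otimes E/\Oo$. By \eqref{X}, $H^1_\Sigma(F,W)$ is the Pontryagin dual of $\cX\otimes_{x_0}\Oo$. It is also the Bloch--Kato group $H^1_f(F,W)$, because Assumption \ref{main}(2) and local duality give $H^1_f(F_v,W)=H^1(F_v,W)$ for $v\in\Sigma$, $v\nmid p$ (cf.\ \cite[section 4]{BK}).

\subsection{Known results}\label{known}
Until section \ref{RTs} we impose the condition
\begin{equation}
\begin{gathered}
F\text{ is imaginary, $F/F^+$ is unramified at all finite places,}\\
\text{and every place of $\Sigma$ is split over $F^+$.}
\end{gathered}\tag{$*$}
\end{equation}

\begin{prop}\label{input}
\begin{enumerate}
\item $R^+$ is topologically generated by traces. The same holds for the rings with auxiliary level introduced in section \ref{aux}.
\item $R^{\en}$ is finite over $\Oo$.
\item If $\rho_1'$, $\rho_2'$ are finitely ramified polarized crystalline lifts of $\rb_1$, $\rb_2$ to characteristic zero, then $\rho_1'\oplus\rho_2'$ is attached to a polarized $\Pi_1'\boxplus\Pi_2'$.
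\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is \cite[Proposition 3.2]{ANT}, which holds for any local conditions stable under $s$. Parts (2) and (3) are \cite[Theorems 2.3.2 and 4.2.1]{BLGGT} for $\rb_1$ and $\rb_2$. These apply because $p\ge2(n_i+1)$, $\zeta_p\notin F$, $\rb_i$ is irreducible on $G_{F(\zeta_p)}$, the local lifting rings at $\Sigma$ are smooth, and Fontaine--Laffaille representations are potentially diagonalizable.
\end{proof}

\section{Deformation rings at auxiliary level}\label{aux}

We use the deformation theory of \cite[\S\S2.1--2.3]{CHT}. Thus $\fg=\ad\rb$ is a $G_{F^+}$-module, on which $c$ acts as minus the adjoint. It is the sum of its block diagonal part $\fg^+$ and its off-diagonal part $\fg^-$, each self-dual under the trace form. We have $H^0(F^+,\fg)=0$. By Assumption \ref{main}(3) some $\gamma\in G_F$ acts trivially on $\fg$ and has $\overline\epsilon(\gamma)\ne1$. Hence $H^0(F,\fg(1))=0$.

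\subsection{Local conditions}
All the finite places of $F^+$ at which we impose conditions split in $F$. For each we choose a place $v$ of $F$ above it, and write $G_v$ for the decomposition group and $R_v$ for the lifting ring. This ring is graded by $s$.

For $v\mid p$, $R_v$ is a power series ring in $n^2+[F_v:\Q_p]\,n(n-1)/2$ variables \cite[\S2.4.1]{CHT}. The number of even ones is the sum of the same expressions for $n_1$ and $n_2$. For the other $v\in\Sigma$, it is a power series ring in $\dim\fg^+$ even and $\dim\fg^-$ odd variables.

Now let $v\notin\Sigma$, with residue field $k_v$ of order $q_v$ and geometric Frobenius lift $\phi_v$. Let $\alpha$ be a simple eigenvalue of $\rb(\phi_v)$. For a lift $\rho$, let $\tilde\alpha$ and $e_\alpha$ be the corresponding eigenvalue and eigenprojection of $\rho(\phi_v)$. We use two kinds of places.
\begin{itemize}
\item At a \emph{Taylor--Wiles place}, $q_v\equiv1\pmod p$. We allow the lifts with $\rho(\tau)-1\in e_\alpha M_ne_\alpha$ for all $\tau$ in inertia. Let $\Delta_v$ be the maximal $p$-quotient of $k_v^\times$. Then $R_v$ is a power series ring in $n^2$ variables over $\Oo[\Delta_v]=\Oo[[t_v]]/((1+t_v)^{\#\Delta_v}-1)$, and $t_v$ is even.
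\item At a \emph{level-raising place}, $q_v\not\equiv\pm1\pmod p$, and $\alpha'=q_v\alpha$ is a simple eigenvalue coming from the other summand of $\rb$. We allow the lifts with $\rho(\tau)-1\in e_\alpha M_ne_{\alpha'}$. Let $x$ be the coordinate in this line of $\rho(\tau)-1$, for a generator $\tau$ of tame inertia, and put $y=\tilde\alpha'-q_v\tilde\alpha$. Then $x$ is odd and $y$ is even. The relation $\phi_v^{-1}\tau\phi_v=\tau^{q_v}$ reads $xy=0$. So $R_v$ is the quotient by $(xy)$ of a power series ring in $x$ and $n^2$ further variables, one of which may be taken to be $y$.
\end{itemize}
In both cases the $n^2$ variables describe $\rho(\phi_v)$.

Let $Q$ be a finite set of Taylor--Wiles places and $v_0$ a level-raising place. We write $R_Q$ for the deformation ring with $Q$ added, and $R_Q'$ for the one with $Q$ and $v_0$ added. Thus $R_Q=R'_Q/(x)$ and $R'_\emptyset=R'_Q/(t_v:v\in Q)$.

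Let $N$ be a finite $\F[G_{F^+}]$-module, with spaces of cocycles $Z_v(N)\subset Z^1(G_v,N)$ containing the coboundaries at the places considered. Write $\Sel(N)$ for the Selmer group and $\Sel^\perp(N)\subset H^1(F^+,N^*(1))$ for the dual Selmer group. If $N$ and $N^*(1)$ have no invariants, the Greenberg--Wiles formula reads
\begin{equation}\label{GW}
\chi(N):=\dim\Sel(N)-\dim\Sel^\perp(N)=\sum_{v\nmid\infty}\big(\dim Z_v(N)-\dim N\big)-\sum_{v\mid\infty}\dim N^{c_v}.
\end{equation}
For $\fg^\pm$ we take the two parts of the tangent space of $R_v$. The terms at $p$ and $\infty$ cancel. So $\chi(\fg^+)=\#Q$, while $\chi(\fg^-)$ is $0$ for $R_Q$ and $1$ for $R'_Q$.

In particular the group $\Sel^\perp(\fg^-)$ for $R$ has dimension $r$. Take a finite Galois extension through which $\rb$, $\overline\epsilon$ and its classes factor. After replacing $\sigma_0$ by $\sigma_0^{p^j}$ for large $j$, we may assume that $\sigma_0$ has order prime to $p$ there. By Chebotarev there is a place $v_0$, split over $F^+$, with this Frobenius. It is a level-raising place, and all the classes restrict to zero at it. We fix this $v_0$. The places of $Q$ do not change the odd local conditions, so for every $R'_Q$ we have
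\begin{equation}\label{odd}
\dim\Sel^\perp(\fg^-)=r,\qquad \dim\Sel(\fg^-)=r+1 .
\end{equation}

\subsection{A second-order dual Selmer group}
Let $\Lambda=\F\oplus\Lambda^-$ be the quotient of $R'_Q$ by all even elements of its maximal ideal. It does not depend on $Q$. By \eqref{odd}, $\dim\Lambda^-=r+1$, and $x\ne0$ in $\Lambda$. The universal deformation over $\Lambda$ is $\rho_\Lambda=(1+\beta)\rb$, for a cocycle $\beta$ with values in $\fg^-\otimes\Lambda^-$. Let $\fe$ be the even part of $\ad\rho_\Lambda$, so that
$$0\to\fg^-\otimes\Lambda^-\to\fe\to\fg^+\to0 .$$
Let $Z_v(\fe)$ be the space of graded continuous $\Oo$-derivations $R_v\to\Lambda$, viewed as cocycles. The resulting Selmer group $\Sel_Q(\fe)$ is the space of graded $\Oo$-derivations $R'_Q\to\Lambda$.

For $v\ne v_0$ a derivation can be prescribed freely on the variables of $R_v$. At $v_0$ there is the single condition $0=\partial(xy)=x\,\partial y$, that is, $\partial y=0$. Therefore
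\begin{equation}\label{chie}
\chi(\fe)=\chi(\fg^+)+(r+1)\chi(\fg^-)-1=\#Q+r .
\end{equation}

Let $L_0/F$ be the extension cut out by $\fg$ and $\mu_{p^\infty}$. The restriction of $\beta$ to $G_{L_0}$ is a homomorphism. Let $L/L_0$ be the extension it cuts out. Then $\rho_\Lambda(G_L)$ consists of scalars.

\begin{lemma}\label{e}
\begin{enumerate}
\item $H^1(\Gal(L/F^+),\fe^*(1))=0$.
\item Every non-zero $G_{F^+}$-submodule of $\fe^*$ meets the submodule $\fg^+$ non-trivially.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) It suffices to treat $\fg(1)$ and the group $\Gal(L/F)$. The element $\gamma$ is central in $\Gal(L_0/F)$ and acts on $\fg(1)$ by a scalar different from $1$. So $H^1(\Gal(L_0/F),\fg(1))=0$. It acts trivially on $\Gal(L/L_0)$, so there is no non-zero equivariant homomorphism $\Gal(L/L_0)\to\fg(1)$. Now use inflation and restriction.

(2) We first show that $H^1(\Gal(L_0/F),\fg^-)=0$. The subgroup acting trivially on $\fg$ is central, and $H^0(F,\fg^-)=0$. So this group embeds in $H^1(\rb(G_F),\fg^-)$. By \cite[Theorem A]{Gu}, a subgroup of $\GL_n(\F)$ without non-trivial normal $p$-subgroups acts semisimply if $n\le p-2$. Hence all extensions between $\rb_1$ and $\rb_2$ as $\rb(G_F)$-modules split, which proves the vanishing.

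Let $\mathfrak B\subset\fg^-\otimes\Lambda^-$ be the span of $\beta(G_{L_0})$. Every non-zero linear form on $\Lambda^-$ sends $\beta$ to a non-zero class. By the vanishing just proved, $\mathfrak B$ is not contained in $\fg^-\otimes\Lambda'$ for any proper subspace $\Lambda'\subset\Lambda^-$.

The module $\fg^-$ is induced from the absolutely irreducible $G_F$-module $\Hom(\rb_2,\rb_1)$. So it is either irreducible, or the sum of two non-isomorphic irreducible modules. In the second case each summand is the graph of an isomorphism $\Hom(\rb_2,\rb_1)\to\Hom(\rb_1,\rb_2)$.

We claim that $[\fw,\fw']\ne0$ for any irreducible submodules $\fw,\fw'\subset\fg^-$. This is clear if $\fg^-$ is irreducible. Otherwise $n\ge3$, since for $n=2$ Assumption \ref{main}(5) shows that $\rb_1/\rb_2$ is not quadratic. By symmetry assume $n_1\ge2$. If the graphs of $\iota$ and $\iota'$ commute, then $a\,\iota'(a')=a'\,\iota(a)$ for all $a,a'\in\Hom(\rb_2,\rb_1)$. Take $a$, $a'$ of rank one with different images. Then both sides vanish. The kernel of $a$ is an arbitrary hyperplane, so $\iota'(a')=0$, which is absurd. This proves the claim. Since the centralizer of $\fw$ in $\fg^-$ is a submodule, it is zero.

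As $\fg^-$ is multiplicity free, $\mathfrak B=\bigoplus_\fw\fw\otimes\Lambda_\fw$, where the subspaces $\Lambda_\fw$ span $\Lambda^-$. An element of $\fe^*$ outside $\fg^+$ has as image in $\fe^*/\fg^+$ a non-zero linear map $\psi:\Lambda^-\to\fg^-$. For $g\in G_{L_0}$, applying $g-1$ to this element gives, up to sign, the image of $\beta(g)$ under
$$\fg^-\otimes\Lambda^-\to\fg^+,\qquad a\otimes\lambda\mapsto[a,\psi(\lambda)].$$
Choose $\fw$ and $\lambda\in\Lambda_\fw$ with $\psi(\lambda)\ne0$, and then $a\in\fw$ not commuting with $\psi(\lambda)$. This shows that the displayed map is non-zero on $\mathfrak B$, and (2) follows.
\end{proof}

\begin{lemma}\label{TW}
There is an integer $h$ with the following property. For every $m\ge1$ there is a set $Q$ of $h$ Taylor--Wiles places with $q_v\equiv1\pmod{p^m}$, for which the groups $\Sel^\perp_Q(\fe)$ and $\Sel^\perp_Q(\fg^+)$ attached to $R'_Q$ vanish.
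\end{lemma}

\begin{proof}
The second group embeds in the first, since $\fg^-(1)$ has no invariants. The first is contained in the finite group $\Sel^\perp_\emptyset(\fe)$. So it is enough to find one place excluding each non-zero class $[\kappa]$ of that group.

By Lemma \ref{e}, the span of $\kappa(G_L)$ meets $\fg^+(1)$ non-trivially. By Assumption \ref{main}(4) there are $\sigma\in G_{F(\zeta_p)}$ and a simple eigenvalue $\alpha$ of $\rb(\sigma)$ whose eigenprojection is not orthogonal to this intersection. Replacing $\sigma$ by $\sigma^{p^m}$, we may assume that it fixes $\mu_{p^m}$. The eigenprojection $e_\alpha$ of $\rho_\Lambda(\sigma)$ lies in $\fe$, and $\langle\kappa(g),e_\alpha\rangle\ne0$ for some $g\in G_L$. Since $\kappa(g\sigma)=\kappa(g)+\kappa(\sigma)$, replacing $\sigma$ by $g\sigma$ if necessary gives $\langle\kappa(\sigma),e_\alpha\rangle\ne0$. This does not change the eigenprojection.

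Choose $v$ split over $F^+$, with Frobenius $\sigma$ in a sufficiently large finite extension. For a ramified homomorphism $\xi:G_v\to\F$, the cocycle $\xi e_\alpha$ lies in $Z_v(\fe)$. Its cup product with $\kappa$ is the cup product of $\xi$ with the non-zero unramified homomorphism $\langle\kappa,e_\alpha\rangle$, so it is non-zero. Thus $v$ excludes $[\kappa]$.
\end{proof}

\subsection{The presentation}
Let $A=\Oo[[X_1,\dots,X_h,b_0,\dots,b_r]]$, with the $X_i$ even and the $b_j$ odd. Write $b$ for the column vector of the $b_j$.

\begin{prop}\label{pres}
For $Q$ as in Lemma \ref{TW} there is a graded isomorphism
$$R'_Q\cong A\big/\big(b_0y,\ Bb,\ (1+t_v)^{\#\Delta_v}-1\ (v\in Q)\big)$$
taking $x$ to $b_0$. Here $B=(B_{ij})_{1\le i\le r,\,0\le j\le r}$, the elements $y$ and $B_{ij}$ are $1+r(r+1)$ distinct variables among the $X_i$, and the $t_v$ are even elements of $\fm_A$.
\end{prop}

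\begin{proof}
By \eqref{GW} and \eqref{odd}, the tangent space of $R'_Q$ has even dimension $h$ and odd dimension $r+1$. So there is a minimal graded presentation $R'_Q=A/\mathcal J$ with $b_0\mapsto x$. Lift the maps $R_v\to R'_Q$ to graded maps from the power series rings presenting the $R_v$ into $A$. Let $\mathcal J_0\subset\mathcal J$ be generated by the images of the local relations, namely $b_0y$ and the $(1+t_v)^{\#\Delta_v}-1$.

We bound $\mathcal J/\mathcal J_0$ by the usual obstruction argument (\cite{Bo}, \cite[\S\S2.2--2.3]{CHT}). A linear form on $\mathcal J/(\mathcal J_0+\fm_A\mathcal J)$ defines an extension of $R'_Q$ by $\F$. Over it the universal deformation lifts locally, within each local condition. The obstruction to a global lift satisfying the local conditions lies in the dual of $\Sel^\perp_Q(\fg)$. If it vanishes the extension splits, and then the form is zero by minimality. This construction commutes with $s$. By Lemma \ref{TW} and \eqref{odd}, $\mathcal J$ is therefore generated by $\mathcal J_0$ and $r$ odd elements. Write these as $\sum_jB_{ij}b_j$, with $B_{ij}\in\fm_A$ even.

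The graded derivations $\partial:A\to\Lambda$ form a space of dimension $h+(r+1)^2$. Since
$$\partial\Big(\sum_jB_{ij}b_j\Big)=\sum_j(\partial B_{ij})\,b_j,\qquad\partial(b_0y)=(\partial y)\,b_0,$$
such a derivation factors through $R'_Q$ exactly when it kills $y$ and all the $B_{ij}$. Let $\delta$ be the dimension of the span of these elements in $\fm_A/(\varpi,\fm_A^2)$. Then $\dim\Sel_Q(\fe)=h+(r+1)^2-\delta$. By \eqref{chie} and Lemma \ref{TW} this dimension is $h+r$. Hence $\delta=1+r(r+1)$. So $y$ and the $B_{ij}$ are part of a system of even coordinates.
\end{proof}

\section{Automorphic forms on definite unitary groups}

\subsection{The multiplicity formula}
Let $G/\Oo_{F^+}$ be the unitary group of the form $\sum_{i=1}^nx_i\overline x_i$. It is compact at infinity, and by $(*)$ it is reductive at every finite place. At a split place we identify it with $\GL_n(F_v)$. The automorphism $g\mapsto\overline g$ of $G$ is then $g\mapsto{}^tg^{-1}$.

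We need the following case of Arthur's multiplicity formula for generic parameters (\cite{Mok}, \cite[Theorem 1.7.1]{KMSW}, \cite{CZ}). The results assumed in those references are supplied by \cite{AGIKMS,HD}.

\begin{thm}\label{arthur}
Let $\Pi$ be polarized and unramified at the inert places. Its packet contains exactly one representation of $G(\A_{F^+})$ having $G(\Oo_{F^+_v})$-fixed vectors at all inert $v$. The component of this representation at a split place is $\Pi_v$. Its automorphic multiplicity is $1$ if $\Pi$ is cuspidal. If $\Pi=\Pi_1'\boxplus\Pi_2'$, with $\Pi_i'$ cuspidal on $\GL_{n_i}$, the multiplicity is $(1+\prod_v\eta_v)/2$, for local signs $\eta_v$ indexed by the places of $F^+$.
\end{thm}

The signs are normalized by a global Whittaker datum and a pure inner twist. With these fixed, $\eta_v=1$ at a split place, and at an inert place $\eta_v$ depends only on $(n_1,n_2)$. At a real place it depends only on the infinitesimal characters of $\Pi_1'$ and $\Pi_2'$. Hence $\eta=\prod_v\eta_v$ is the same for all the sums arising in Proposition \ref{input}(3).

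Every automorphic representation of $G$ has a base change, which is an isobaric sum of conjugate self-dual discrete representations \cite[Corollaire 5.3]{Lab}. If the residual representation is $\rb$, the summands are cuspidal. Otherwise two constituents of $\rb$ would differ by $\overline\epsilon$, contrary to $H^0(F,\fg(1))=0$. So Theorem \ref{arthur} accounts for all the forms that we will meet.

\subsection{A local computation}
Let $v\nmid p$ be split, $q=q_v$, $K_v^{\max}=\GL_n(\Oo_{F_v})$ and $\delta_v=\diag(\varpi_v,1,\dots,1)$, where $\varpi_v$ corresponds to $\phi_v$. Let $K_0(j)$, respectively $K_1(j)$, be the subgroup of matrices whose first column is congruent to ${}^t(*,0,\dots,0)$, respectively ${}^t(1,0,\dots,0)$, modulo $\varpi_v^j$. An irreducible generic representation has $K_1(j)$-fixed vectors if and only if its conductor exponent is at most $j$, and they form a line if it equals $j$ \cite{JPSS}. Let $U_v=[K_1(1)\delta_vK_1(1)]$.

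\begin{lemma}\label{local}
Let $\pi$ be irreducible and generic, with $\pi^{K_1(1)}\ne0$. In terms of the parameter of $\pi|\det|^{(1-n)/2}$, one of the following holds.
\begin{enumerate}
\item[(a)] $\pi$ is unramified, $\pi^{K_1(1)}=\pi^{K_0(1)}$, and $U_v$ has the same characteristic polynomial as $\phi_v$.
\item[(b)] The parameter is a tamely ramified character $\psi$ plus an unramified representation. Then $\pi^{K_1(1)}$ is a line, on which $U_v$ acts by $\psi(\phi_v)$ and $K_0(1)/K_1(1)=k_v^\times$ acts by $\psi$.
\item[(c)] Inertia acts unipotently, and the monodromy has rank one. Then $\pi^{K_1(1)}=\pi^{K_0(1)}$ is a line. If $U_v$ acts on it by $\alpha_1$, the monodromy maps a $q\alpha_1$-eigenline of $\phi_v$ onto an $\alpha_1$-eigenline.
\end{enumerate}
In case (a), let $\alpha_1,\dots,\alpha_n$ be the eigenvalues, and suppose $\alpha_1$ is simple. Let $d$ be the projection of the spherical line to the $\alpha_1$-eigenline of $U_v$, and let $d^*$ be the restriction of $[K_v^{\max}\delta_vK_0(1)]$ to that eigenline. Then
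\begin{equation}\label{cfun}
d^*d=dd^*=\alpha_1\prod_{l\ne1}\frac{\alpha_1-q^{-1}\alpha_l}{\alpha_1-\alpha_l}.
\end{equation}
\end{lemma}

\begin{proof}
These are the parameters of conductor exponent at most one. The space $\pi^{K_1(1)}$ maps isomorphically onto the $(1+\varpi_v\Oo_{F_v})\times\GL_{n-1}(\Oo_{F_v})$-invariants of the normalized Jacquet module for $\GL_1\times\GL_{n-1}$, and $U_v$ becomes $q^{(n-1)/2}\delta_v$. The geometric lemma then gives (a)--(c).

For $j\ge0$, comparing supports and degrees shows that on the spherical line
$$[K_v^{\max}\delta_vK_0(1)]\circ U_v^j=[K_v^{\max}\delta_v^{j+1}K_v^{\max}].$$
By Macdonald's formula \cite[III.2 and V.3]{Mac}, the right side acts by
$$\sum_i\alpha_i^{j+1}\prod_{l\ne i}\frac{\alpha_i-q^{-1}\alpha_l}{\alpha_i-\alpha_l},$$
which is a polynomial in the $\alpha_i$. The eigenprojection is $\prod_{l\ne1}(U_v-\alpha_l)/(\alpha_1-\alpha_l)$, and \eqref{cfun} follows.
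\end{proof}

\subsection{The modules}
Let $\mathcal L$ be the Weyl module over $\Oo$ for the weight of $\Pi_1\boxplus\Pi_2$. For a level $K$ put
$$S(K)=\{f:G(F^+)\backslash G(\A_{F^+}^\infty)\to\mathcal L\ :\ f(gk)=k_p^{-1}f(g)\text{ for }k\in K\}.$$
At $v\in\Sigma$, $v\nmid p$, take $K_v=K_1(j_v)$, where $j_v$ is the conductor exponent of $\rho_1\oplus\rho_2$. At $v\in Q$ take the kernel of $K_0(1)\to\Delta_v$. Elsewhere take $G(\Oo_{F_v^+})$.

Localize $S(K)$ at the maximal ideal attached to $\rb$ in the algebra of unramified Hecke operators at split places. Let $M_Q$ be the direct summand on which $U_v$ is residually the chosen eigenvalue $\alpha$, for each $v\in Q$. Define $M'_Q$ in the same way, but with $K_{v_0}=K_0(1)$ and the corresponding condition on $U_{v_0}$. Put $M=M_\emptyset$, $M'=M'_\emptyset$ and $\Delta_Q=\prod_{v\in Q}\Delta_v$.

\begin{prop}\label{modules}
\begin{enumerate}
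\item The rings $R_Q^+$ and $R_Q'^+$ act on $M_Q$ and $M'_Q$, compatibly with the Hecke operators and with $\Delta_Q$. After tensoring with $\overline\Q_p$, each module is a sum of distinct characters.
\item $M_Q$ and $M'_Q$ are free over $\Oo[\Delta_Q]$, with coinvariants $M$ and $M'$.
\item They carry perfect $\Oo[\Delta_Q]$-bilinear pairings, for which $R_Q'^+$ acts by self-adjoint operators.
\item There are $R_Q'^+$-linear maps $d:M_Q\to M'_Q$ and $d^*:M'_Q\to M_Q$ with $\langle df,f'\rangle=\langle f,d^*f'\rangle$. Both composites equal $uy$, for a unit $u\in R_Q'^+$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\Pi$ contribute. At $v\in Q$ case (c) of Lemma \ref{local} is impossible, because $\alpha$ is simple and $q_v\equiv1$. At $v_0$ case (b) is impossible. So $\rho_\Pi$ satisfies our local conditions, and by Lemma \ref{points} it defines a point of the deformation ring. By Theorem \ref{arthur} and Lemma \ref{local}, $\Pi$ contributes exactly one line. By Proposition \ref{input}(1) and Chebotarev, the image of the even part of the deformation ring in the product over all these $\Pi$ is the Hecke algebra. The compatibility with $\Delta_Q$ is Lemma \ref{local}(b).

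(2) The group $G(F^+)$ has no element of order $p$, since $[F(\zeta_p):F]=p-1>n$. So $S(K)$ is free over $\Oo[\Delta_Q]$, and its coinvariants are the forms of level $K_0(1)$ at $Q$. Only case (a) contributes at that level, and there \eqref{cfun} is a unit. Hence the maps $d$ at the places of $Q$ identify the coinvariants with $M$ and $M'$.

(3) By Assumption \ref{main}(1) the weight lies in the lowest alcove, so $\mathcal L/\varpi$ is irreducible. The contravariant form on $\mathcal L$, which satisfies $(ka,\overline ka')=(a,a')$, is therefore perfect. Put $w=\prod_v\delta_v^{j_v}$, where $j_v=1$ at the auxiliary places in the level. Define
$$\{f,f'\}=\int_{G(F^+)\backslash G(\A^\infty_{F^+})}\big(f(g),f'(\overline gw)\big)\,dg,\qquad\operatorname{vol}(K)=1 .$$
We have $w^{-1}\overline Kw=K$, and the stabilizers have order prime to $p$. So this is a perfect $\Oo$-valued pairing. The adjoint of $g\in\GL_n(F_v)$ is $\delta_v^{-j_v}\,{}^tg\,\delta_v^{j_v}$. This anti-involution preserves $K_v$ and fixes the diagonal matrices. Hence the unramified Hecke operators, the $U_v$ and the elements of $\Delta_Q$ are self-adjoint. Now put $\langle f,f'\rangle=\sum_{a\in\Delta_Q}\{af,f'\}\,a^{-1}$.

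(4) Summing over $K_{v_0}^{\max}/K_0(1)$ in the integral shows that the inclusion of the forms of maximal level at $v_0$ has adjoint $[K_{v_0}^{\max}\delta_{v_0}K_0(1)]$. So the maps $d$, $d^*$ of Lemma \ref{local} are adjoint. In \eqref{cfun}, the factor for the eigenvalue $\tilde\alpha'$ is a unit times $y$. The product of the other factors is a unit of $R_Q'^+$, because $\alpha$ and $\alpha'$ are simple. On the lines of type (c), both $d^*$ and $y$ vanish.
\end{proof}

\section{A criterion for self-dual modules}\label{crit}

With $A$, $y$ and $B$ as in Proposition \ref{pres}, put
$$\cR'=A/(b_0y,Bb),\qquad\cR=\cR'/(b_0),\qquad P'=\cR'^+,\qquad P=\cR^+ .$$
Ideals of the form $(Bb)$ were studied by Herzog \cite{He}; we prove the facts we need. Let $B^\circ$ be the square matrix obtained by deleting column $0$ of $B$, and let $\Theta=\det B^\circ$. The scheme $\Spec P'$ is the union of the reduced images of three loci:
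$$Z_{\en}:\ b=0,\qquad Z_{\cu}:\ b_0=\Theta=0,\qquad Z_{\nw}:\ y=0 .$$
The first two make up $\Spec P$. We will see that $P'$ and $P$ are Gorenstein of dimension $h+1$. Let $\omega$ be the canonical module of $P'$. By a \emph{self-dual module} we mean a maximal Cohen--Macaulay $P'$-module $N$ with a bilinear pairing $N\times N\to\omega$ that induces an isomorphism $N\cong\Hom(N,\omega)$.

\begin{thm}\label{criterion}
Let $N$ and $N'$ be self-dual modules of rank at most one at each generic point, and suppose that $P'$ acts on $N$ through $P$. Suppose there are linear maps $d:N\to N'$ and $d^*:N'\to N$ with $\langle df,f'\rangle=\langle f,d^*f'\rangle$, whose two composites equal $uy$ for a unit $u$.
\begin{itemize}
\item If $Z_{\en}\subset\Supp N$, then $N\cong\cR^+$.
\item Otherwise $N=0$ or $N\cong\cR^-$.
\end{itemize}
\end{thm}

If $r=0$, then $P'$ is a hypersurface and $P$ is regular, and the theorem follows from the Auslander--Buchsbaum formula. We assume $r\ge1$ for the rest of this section.

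\begin{lemma}\label{resolution}
Let $(Z,a)$ be $(Z_{\nw},r+1)$ or $(Z_{\cu},r)$. There is a projective surjection $Y\to Z$, with $Y$ regular and integral, which is an isomorphism outside closed subsets of codimension at least two in both schemes. Its closed fibre is $\mathbf P^{a-1}_\F$. There is a line bundle $\ell$ on $Y$, restricting to $\Oo(-1)$ on this fibre, with $\omega_Y\cong\ell^{\,a-r-2}$. The group $\Pic Y$ has no $2$-torsion.
\end{lemma}

\begin{proof}
Let $D$ be the power series ring over $\Oo$ in the even coordinates on $Z$ other than the entries of the relevant matrix, $B$ or $B^\circ$. Let $V=D^a$, and let $\ell\subset V$ be the tautological line on $\mathbf P(V)$. Let $Y_0$ be the total space of the bundle
$$\Hom(V/\ell,D^r)\oplus\ell^{\otimes2}.$$
A point of $Y_0$ consists of a line, a matrix killing it, and a tensor $z\in\ell^{\otimes2}$. Forgetting the line and putting $(b_ib_j)=z$ maps $Y_0$ onto the uncompleted version of $Z$. This map is an isomorphism where $z\ne0$ or the matrix has rank $a-1$, since there $\ell$ is the image of $z$ or the kernel of the matrix. The complement is empty or has codimension $r-a+3\ge2$ in $Y_0$. The canonical bundle of $Y_0$ is $\ell^a\otimes\ell^{-r}\otimes\ell^{-2}$.

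Let $Y$ be the base change of $Y_0$ to $Z$. It is regular by excellence, and connected because its closed fibre is. By proper base change $H^1(Y,\mu_2)=H^1(\mathbf P^{a-1}_\F,\mu_2)$, which comes from $\Oo^\times$. The Kummer sequence gives $\Pic(Y)[2]=0$.
\end{proof}

So the three loci are irreducible, and each has dimension $h+1$. Hence $\cR'$ and $\cR$ are complete intersections. Each has as many odd relations as odd variables, so its canonical module has an even generator. It follows that $P'$ and $P$ are Gorenstein and that $\cR^-$ is self-dual.

The scheme $Z_{\en}$ is regular. Its intersection with $Z_{\cu}$ is the hypersurface $\Theta=0$. This hypersurface is normal, being regular where $B^\circ$ has rank $r-1$. The other two pairwise intersections are obtained from $Z_{\en}$ and $Z_{\cu}$ by setting the free variable $y$ to zero. So all three are irreducible, and so is the triple intersection. Let $\ft$ be the generic point of the latter.

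At $\ft$ the matrix $B$ has rank $r$. So $Bb=0$ says that $b$ is $\lambda$ times the vector of signed maximal minors of $B$, for one odd parameter $\lambda$, and then $b_0=\lambda\Theta$. With $z=\lambda^2$ we get
\begin{equation}\label{triple}
P'_\ft=C/(z\Theta y),\qquad P_\ft=C/(z\Theta),\qquad\cR^-_\ft\cong C/(\Theta),
\end{equation}
where $C$ is a regular local ring with parameters $z,\Theta,y$. In particular $P'$ and $P$ are generically reduced, hence reduced. At a prime of height one, $P'$ is either regular or one of the three nodes visible in \eqref{triple}.

We will use the following fact. A torsion-free module over a node, of rank at most one on each branch, is either free or a direct sum of modules on the two branches. This holds because the normalization has colength one.

\begin{proof}[Proof of Theorem \ref{criterion}]
Suppose first that $N\ne0$ is supported on $Z_{\cu}$. Outside codimension two, $N$ and $\cR^-$ are line bundles on $Z_{\cu}$ whose square is the canonical bundle. By Lemma \ref{resolution} these line bundles are isomorphic. Both modules satisfy Serre's condition $S_2$, so $N\cong\cR^-$.

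From now on assume $Z_{\en}\subset\Supp N$. Since $d$ is an isomorphism away from $y=0$, the modules $N$ and $N'$ have the same ranks on $Z_{\en}$ and on $Z_{\cu}$.

\emph{Step 1. If $Z$ is a component of $\Supp N$, then $N'$ is free of rank one at the generic point $\fd$ of $Z\cap Z_{\nw}$.}

Otherwise $N'_\fd$ is a direct sum over the two branches. The sum is orthogonal, so its part on $Z$ is self-dual. This part and $N_\fd$ are free of rank one over the valuation ring $\Oo_{Z,\fd}$, which has uniformizer $y$. Let $f'$ and $f$ be generators, and write $df=af'$. The elements $\langle f,f\rangle$ and $\langle f',f'\rangle$ both generate the canonical module of $\Oo_{Z,\fd}$. So $\langle df,df\rangle=uy\langle f,f\rangle$ shows that $a^2$ has valuation one, which is impossible.

\emph{Step 2. The support of $N$ contains $Z_{\cu}$.}

Let $e\in\{0,1\}$ be the rank of $N$ on $Z_{\cu}$. Let $N''$ be the kernel of $y$ on $N'$. By Step 1 it has rank one on $Z_{\nw}$. The pairing restricts to a map $N''\otimes N''\to\omega[y]=\omega_{Z_{\nw}}$.

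This map is an isomorphism at the points of codimension one outside $\Supp N$, because there $N''=N'$. At a point $\fd$ as in Step 1, write the node as $\xi y=0$. Then $N''_\fd=\xi N'_\fd$ and $\omega[y]_\fd=\xi\omega_\fd$, so the map vanishes to order exactly one.

On the resolution $Y$ of $Z_{\nw}$, the divisor corresponding to $Z_{\en}\cap Z_{\nw}$ is cut out by the section $z$ of $\ell^2$. The divisor corresponding to $Z_{\cu}\cap Z_{\nw}$ is cut out by the coordinate $b_0$ on $\ell$, a section of $\ell^{-1}$. So the line bundle defined by $N''$ on $Y$ has square
$$\omega_Y\otimes\ell^{-2}\otimes\ell^{\,e}=\ell^{\,e-3}.$$
The degree of this bundle on $\mathbf P^r_\F$ must be even. Hence $e=1$.

\emph{Step 3. $N$ is free over $P$ at the generic point of $Z_{\en}\cap Z_{\cu}$.}

Suppose not. Then $N$ splits there, and by $S_2$ it is an orthogonal sum of self-dual modules on the two components. Localize at $\ft$ and identify $\omega_\ft$ with $C/(z\Theta y)$.

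The summand on $Z_{\en}$ is free over the regular ring $C/(z)$. For a generator $f$, the element $\langle f,f\rangle$ generates the annihilator $(\Theta y)$ of $z$. The module $N''_\ft$ has depth two, being the kernel of an endomorphism of $N'_\ft$. So it is free over $C/(y)$, with a generator $f''$. The annihilator of $y$ is $(z\Theta)$, and by Step 2 the pairing on $N''$ vanishes to order one along $z=0$ and along $\Theta=0$, and nowhere else. Thus
$$\langle df,df\rangle=u_1\Theta y^2,\qquad\langle f'',f''\rangle=u_2z^2\Theta^2,\qquad u_1,u_2\in C^\times .$$

Now localize further at $\fd=(z,y)$. By Step 1, $N'_\fd$ is free, say on $f'$. We have $df=a_1yf'$ and $f''=a_2zf'$ for some $a_1,a_2$. Hence
$$a_1^2\langle f',f'\rangle\equiv u_1\Theta\pmod z,\qquad a_2^2\langle f',f'\rangle\equiv u_2\Theta^2\pmod y .$$
So $u_2\Theta/u_1$ is a square in the fraction field of $C/(z,y)$. But it is a uniformizer of this valuation ring, a contradiction.

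\emph{Step 4. $N$ is free over $P$.}

By Steps 2 and 3, $N$ is invertible outside codimension two. Its square is trivial there, since $P$ is Gorenstein. By the regularity of $Z_{\en}$ and by Lemma \ref{resolution}, its restrictions to $Z_{\en}$ and $Z_{\cu}$ are trivial outside codimension two. Let $f_1$ and $f_2$ be generators. At the generic point of $H=Z_{\en}\cap Z_{\cu}$ we have $f_2=gf_1$, for a rational function $g$ on $H$.

Trivialize the canonical module of $P$. The functions $\langle f_i,f_i\rangle^{\pm1}$ are regular outside codimension two, so they are integral over the ring of their component. Hence $g^2$ and $g^{-2}$ are integral over the ring of $H$. As $H$ is normal, $g$ is a unit on $H$, and it lifts to a unit on $Z_{\en}$. Rescaling $f_1$, we may assume $g=1$. Then $(f_1,f_2)$ generates $N$ at every prime of height at most one. Both $N$ and $P$ satisfy $S_2$, so $N\cong P$.
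\end{proof}

\section{The multiplicity formula and $R=T$ theorems}\label{RTs}

Assumption \ref{main} remains in force, but $(*)$ is assumed only where stated.

\begin{thm}\label{mult}
Suppose $(*)$ holds. Then $M\cong R^\eta$ as $R^+$-modules. In particular, if $\fm$ is the maximal ideal of $R^+$, then $\dim_\F M/\fm M$ is $1$ for $\eta=+$ and $r$ for $\eta=-$.
\end{thm}

\begin{thm}\label{RT}
Let $F$ be any CM or totally real field.
\begin{enumerate}
\item $R$ is reduced, and finite and flat over $\Oo$. It has a graded presentation
$$R=\Oo[[X_1,\dots,X_g,b_1,\dots,b_r]]/(f_1,\dots,f_g,\ \mathbf Bb),$$
where $b={}^t(b_1,\dots,b_r)$ is odd, and the $X_i$, the $f_i$ and the entries of the $r\times r$ matrix $\mathbf B$ are even.
\item Every $\overline\Q_p$-point of $R$ gives $\rho_\Pi$ for some $\Pi\in\cA$. This $\Pi$ is cuspidal if and only if the point does not factor through $R^{\en}$.
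\item The natural map $R^+\to\T$ is an isomorphism of Gorenstein rings.
\end{enumerate}
\end{thm}

The two theorems are proved together.

\subsection{Patching}

\begin{prop}\label{patch}
Suppose $(*)$ holds. Then $R$ is a quotient of $\cR$ by $h$ even elements. If $\eta=+$, then $M\cong R^+$. If $\eta=-$, then $M=0$ or $M\cong R^-$.
\end{prop}

\begin{proof}
For each $m$ choose $Q_m$ as in Lemma \ref{TW}. Put $S=\Oo[[t_1,\dots,t_h]]$ and $\fa=(t_1,\dots,t_h)$. Proposition \ref{pres} gives a surjection $\cR'\to R'_{Q_m}$ and a map $S\to P'$ for which $\cR/\fa\cong R$.

For fixed $j$ and large $m$, the modules $M_{Q_m}/\fm_S^j$ and $M'_{Q_m}/\fm_S^j$ are free of constant rank over $S/\fm_S^j$. Consider them together with all the structures of Proposition \ref{modules}, and with the reductions of $u$, of $S\to P'$ and of $\cR\to R$ modulo the $j$th powers of the maximal ideals. There are finitely many such data up to isomorphism. The usual diagonal argument therefore gives:
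\begin{itemize}
\item a map $S\to P'$ and a graded isomorphism $\cR/\fa\cong R$;
\item a $P$-module $N$ and a $P'$-module $N'$, finite and free over $S$, with $N/\fa\cong M$ and $N'/\fa\cong M'$;
\item perfect $S$-valued pairings for which $P'$ is self-adjoint, and adjoint maps $d$, $d^*$ whose composites are $uy$.
\end{itemize}
The two modules are maximal Cohen--Macaulay. By local duality, $\Hom_S(-,S)\cong\Hom_{P'}(-,\omega)$ on $P'$-modules finite over $S$. So they are self-dual.

Any component of the support of $N$ or $N'$ is finite and surjective over $\Spec S$. So it contains a point of characteristic zero above $\fa$. By Proposition \ref{modules}(1) and Nakayama's lemma the module is cyclic at that point. Hence its generic ranks are at most one, and Theorem \ref{criterion} applies. It remains to show that $Z_{\en}\subset\Supp N$ if and only if $\eta=+$.

Suppose $Z_{\en}\subset\Supp N$. A point as above gives a $\Pi$ which occurs in $M$ and comes from $R^{\en}$. By Proposition \ref{input}(3) it has the form $\Pi_1'\boxplus\Pi_2'$, so $\eta=+$.

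Conversely suppose $\eta=+$. For $\zeta\in\mu_{p^\infty}^h$, let $\fa_\zeta\subset S$ be the kernel of $t_i\mapsto\zeta_i-1$. For each $m$, the ring $P/I_\infty$ of $Z_{\en}$ is finite over $S$ by Proposition \ref{input}(2). It has the same dimension as $S$, so it has a point above $\fa_\zeta$. For large $m$ this is a reducible point of $R_{Q_m}$. By Proposition \ref{input}(3), Theorem \ref{arthur} and Lemma \ref{local}, it occurs in $M_{Q_m}$.

So for each $j$ and all large $m$, the module $M_{Q_m}/(I_\infty,\fa_\zeta,\varpi^j)$ has length at least $j$. The same then holds for $N$. Thus the support of the finite $S$-module $N/I_\infty N$ contains every $\fa_\zeta$. These primes are Zariski dense, so the support has dimension $h+1$, and $Z_{\en}\subset\Supp N$.
\end{proof}

\subsection{Descent}

\begin{lemma}\label{field}
There is a CM field $F'\supset F$, multiquadratic over $F^+$, with the following properties. The places of $\Sigma$ split completely in $F'$, Assumption \ref{main} and $(*)$ hold over $F'$, and the sign over $F'$ is $+$.
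\end{lemma}

\begin{proof}
We adjoin square roots of elements of $F^+$. We choose each of them to have odd valuation at a new prime, so that the image of $\rb\oplus\overline\epsilon$ does not change. The base changes of the $\Pi_i$ then remain cuspidal.

If $F$ is totally real, first adjoin the square root of a totally negative element which is a square at $\Sigma$. So we may assume $F=F^+(\sqrt a)$ is imaginary. Next adjoin $\sqrt{a'}$, where $a'$ is totally positive and $a'/a$ is a square at the places below $\Sigma$ and at those ramified in $F/F^+$. The resulting field $F_1$ satisfies $(*)$.

Finally adjoin the square roots of three totally positive elements which are squares below $\Sigma$ and above $2$. A decomposition group in $\Gal(F'^+/F_1^+)=(\mathbf Z/2)^3$ has order at most four. So every place of $F_1^+$ has an even number of places above it. Normalize the signs $\eta_v$ by data pulled back from $F_1^+$. Then conjugate places have equal signs, and the product is $+1$.
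\end{proof}

\begin{proof}[Proof of Theorem \ref{RT}]
Suppose first that $(*)$ holds and $\eta=+$. By Theorem \ref{arthur}, the representations occurring in $M$ are exactly the members of $\cA$. Since $M\cong R^+$, we get $R^+=\T$. With Proposition \ref{input}(3) this also gives (2).

The ring $R$ is finite over $R^+$, hence over $\Oo$. So $R=\cR/\fa$ is a flat complete intersection, and $\Hom_\Oo(R,\Oo)$ is generated by an even linear form. Let $E_1$ be a field factor of $R^+[1/p]$. Multiplication is then a non-degenerate symmetric form on $R^-\otimes_{R^+}E_1$. So this space is either zero or contains an invertible element. In the second case $R\otimes_{R^+}E_1$ is a quadratic \'etale algebra over $E_1$. Hence $R$ is reduced.

Now let $F$ be arbitrary. Choose $F'$ as in Lemma \ref{field}, let $R_{F'}$ be its deformation ring, and put $\Gamma=\Gal(F'/F)$. An element $\sigma\in G_F$ sends a polarized deformation $\rho$ over $F'$ to $g\mapsto\rho(\sigma g\sigma^{-1})$, with the pairing
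$$\epsilon(\sigma)^{n-1}\big\langle\,\cdot\,,\rho(c\sigma c\sigma^{-1})\,\cdot\,\big\rangle.$$
We identify the reductions by $\rb(\sigma)$. This defines an action of $\Gamma$ on $R_{F'}$ commuting with $s$.

If a deformation is fixed by $\Gamma$, the isomorphisms with its conjugates are unique, so they extend it to $G_F$. The extension is unramified outside $\Sigma$, since inertia there acts through a $2$-group and is residually trivial. Thus $R$ is the largest quotient of $R_{F'}$ on which $\Gamma$ acts trivially.

The point $x_0$ gives a map $R_{F'}\to\Oo$ invariant under $\Gamma\times\langle s\rangle$; let $\mathfrak p$ be its kernel. Choose a minimal presentation of $R_{F'}$ whose variables lie in $\mathfrak p$, and whose variables and relations are eigenvectors for this elementary abelian $2$-group. There are as many relations as variables. The linear terms of the relations give an equivariant square presentation matrix for $\mathfrak p/\mathfrak p^2$. This module is finite, because $R_{F'}$ is reduced. So each character of $\Gamma\times\langle s\rangle$ occurs equally often among the variables and among the relations.

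To obtain $R$ we set to zero the variables not fixed by $\Gamma$. This kills the relations not fixed by $\Gamma$, and leaves a presentation as in (1). Being finite over $\Oo$, the ring $R$ is therefore a flat complete intersection, and $R^+$ is Gorenstein. As $R[1/p]$ is a quotient of the \'etale algebra $R_{F'}[1/p]$, the ring $R$ is reduced. This proves (1).

The surjection $R_{F'}\to R$ is graded. So the irreducible summands of a point of $R$ stay irreducible over $F'$, where they are automorphic. They are automorphic over $F$ by solvable descent \cite[Lemma 2.2.2]{BLGGT}. This proves (2).

Finally, $R^+$ is reduced and flat, and it is generated by traces because $R_{F'}^+$ is. By (2) and Lemma \ref{points}, its $\overline\Q_p$-points are the members of $\cA$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mult}]
By Proposition \ref{patch} we need only show that $M\ne0$ if $R^-\ne0$. In that case $R$, being reduced and flat, has a point of characteristic zero outside $R^{\en}$. By Theorem \ref{RT}(2) it gives a cuspidal $\Pi\in\cA$, and this occurs in $M$ by Theorem \ref{arthur}.
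\end{proof}

\subsection{Congruences and Selmer groups}

\begin{thm}\label{cong}
Let $F$ be any CM or totally real field. Then
$$\T^{\cu}/I\T^{\cu}\cong R^{\en}/\operatorname{Fitt}_{R^{\en}}(\cX).$$
The group $H^1_f(F,W)$ is finite, and
$$\#\,\T^{\cu}/J=\#H^1_f(F,W).$$
In particular, $\cA$ contains a cuspidal representation if and only if $H^1_f(F,W)\ne0$.
\end{thm}

\begin{proof}
Use the presentation in Theorem \ref{RT}(1). Both $(f,\mathbf Bb)$ and $(f,b)$ are regular sequences, and the matrix expressing the first in terms of the second has determinant $\det\mathbf B$. By Wiebe's lemma \cite[\S2.3]{BH}, the annihilator of $R^-$ in $R$ is generated by $\det\mathbf B$.

Since $R$ is reduced and flat, this annihilator consists of the functions vanishing at all points outside $R^{\en}$. By Theorem \ref{RT} we get
\begin{equation}\label{Tcusp}
\T^{\cu}=R^+/(\det\mathbf B).
\end{equation}
On the other hand, $\mathbf B$ is a square presentation matrix for $\cX$ over $R^{\en}$. This proves the first formula.

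The localization of $R[1/p]$ at $x_0$ is $E$, so $\cX\otimes_{x_0}\Oo$ is finite. Its order is $\#\Oo/x_0(\det\mathbf B)$, which by \eqref{Tcusp} is $\#\T^{\cu}/J$. Its Pontryagin dual is $H^1_f(F,W)$.
\end{proof}

\subsection{Deformations of a non-split extension}
Suppose $r\ge1$, and let $\rho_0$ be the extension of $\rb_2$ by $\rb_1$ given by a non-zero Selmer class. Following \cite{BK}, let $R_\Sigma$ classify the crystalline deformations of $\rho_0$ which are unramified outside $\Sigma$ and whose trace is invariant under $g\mapsto\epsilon(g)^{1-n}cg^{-1}c$.

\begin{thm}\label{nonsplit}
If $r=1$, then $R_\Sigma\cong\T^{\cu}$. If $r\ge2$, then $R_\Sigma$ is not finite over $\Oo$.
\end{thm}

\begin{proof}
If $r\ge2$, moving the extension class in an independent direction gives a surjection $R_\Sigma\to\F[[X]]$.

Let $r=1$. The element $b_1$ generates $R^-$ and is not a zero divisor in $R/(\det\mathbf B)$. Over this ring, divide the upper right block of the universal deformation by $b_1$, and multiply the lower left block by $b_1$. By \eqref{Tcusp} we obtain a deformation of $\rho_0$ over $\T^{\cu}$. It is crystalline, being a lattice in a crystalline representation. Since traces generate $\T^{\cu}$, we get a surjection $\varphi:R_\Sigma\to\T^{\cu}$.

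By \cite[Theorem 2.11]{BK} the ideal of reducibility of $R_\Sigma$ is principal, say generated by $a$. We have $\varphi(a)\in I\T^{\cu}$. Over $R_\Sigma/(a)$ the universal deformation is upper triangular \cite{Ur}. Its diagonal blocks are crystalline, and they are polarized because the decomposition of the trace is unique \cite[Proposition 1.5.1]{BC}. They define a map $R^{\en}\to R_\Sigma/(a)$.

By \eqref{X}, the extension class is a map $\cX\to R_\Sigma/(a)$. It sends a generator of $\cX\cong R^{\en}/(\det\mathbf B)$ to a unit, since $\rho_0$ is not split. So $\det\mathbf B$ maps to zero. After rescaling, the deformation is then defined over the image of $R^{\en}/(\det\mathbf B)$, and by universality this image is all of $R_\Sigma/(a)$.

Thus $\#R_\Sigma/(a)\le\#R^{\en}/(\det\mathbf B)=\#\T^{\cu}/I\T^{\cu}$. The last ring is finite, as no cuspidal point lies on $R^{\en}$. Hence $\varphi$ is an isomorphism modulo $a$, and $\varphi(a)$ is not a zero divisor. We conclude as in the criterion of \cite[Theorem 7.1]{BK}: the kernel of $\varphi$ lies in $(a)$, so it equals $a\ker\varphi$, and it vanishes by Nakayama's lemma.
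\end{proof}

\section{An example over $\Q$ -- Yoshida lifts}\label{yoshida}

Let $N$ be square-free. Let $f$ and $g$ be newforms for $\Gamma_0(N)$ of weights $2$ and $k\ge4$. Take $\Sigma$ to consist of $p$ and the primes dividing $N$, and take for $\Pi_1$, $\Pi_2$ the unitary representations attached to $f$, $g$. Then $\rho_1\oplus\rho_2$ is a Tate twist of $\rho_f(k/2-1)\oplus\rho_g$, the Galois representation of a Yoshida lift.

\begin{thm}\label{yo}
Let $p>\max(k,17)$ be prime to $N$. Suppose that for each prime $l\mid N$ we have $l^4\not\equiv1\pmod p$, and that $\rb_f$ and $\rb_g$ are ramified at $l$. Suppose also that the image of $G_{\Q(\zeta_p)}$ under $\rb_f\times\rb_g$ contains a conjugate of $\SL_2(\F_p)\times\SL_2(\F_p)$.
\begin{enumerate}
\item The group $H^1_f\big(\Q,\Hom(\rho_g,\rho_f(k/2-1))\otimes E/\Oo\big)$ is finite of order $\#\T^{\cu}/J$.
\item Let $\rho:G_\Q\to\GL_4(\overline\Q_p)$ be irreducible and unramified outside $Np$, with $\rho^\vee\cong\rho(1-k)$ and with semisimplified reduction $\rb_f(k/2-1)\oplus\rb_g$. Suppose $\rho$ is crystalline at $p$, with the Hodge--Tate weights of $\rho_f(k/2-1)\oplus\rho_g$. Then $\rho$ is attached to a Siegel cusp form of genus two and weight $k/2+1$, unramified outside $N$.
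\end{enumerate}
\end{thm}

\begin{proof}
We check Assumption \ref{main}. Condition (1) holds because $k-1\le p-2$.

At $l\mid N$, each $\rb_i$ is a non-split extension of an unramified character $\chi_i$ by $\chi_i\overline\epsilon$, and $(\chi_1/\chi_2)^2=1$. A non-zero map $\rb_i\to\rb_j(1)$ would force $\chi_i=\chi_j\overline\epsilon$ or $\chi_i=\chi_j\overline\epsilon^{\,2}$. Either gives $l^4\equiv1$, so (2) holds.

The subgroup $\SL_2(\F_p)^2$ gives (4) and the irreducibility in (3).

By Dickson's theorem, the projective images of $\rb_f$ and $\rb_g$ are $\mathrm{PSL}_2$ or $\mathrm{PGL}_2$ of finite fields. The two summands of $\rb$ have the same determinant. So the projective image of $\rb$ maps to the product of these groups with kernel of order at most two. Its abelian quotients therefore have order at most $8$. As $p-1>16$, some $\gamma$ has $\rb(\gamma)$ scalar and $\overline\epsilon(\gamma)\ne\pm1$. This completes (3).

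For (5), multiply $\gamma$ by an element of $G_{\Q(\zeta_p)}$ with four distinct eigenvalues $a_1^{\pm1}$, $a_2^{\pm1}$, where $a_1=\overline\epsilon(\gamma)a_2$. At most six values of $a_2\in\F_p^\times$ are excluded, so such an element exists.

Part (1) is now Theorem \ref{cong}. By Lemma \ref{points} and Theorem \ref{RT}, a Tate twist of $\rho$ is attached to a self-dual cuspidal representation of $\GL_4(\A_\Q)$. It is of symplectic type, because its archimedean parameter is a sum of two distinct irreducible symplectic representations. By \cite{GT} it descends to a holomorphic Siegel cusp form.
\end{proof}

\begin{rem}
For given $f$ and $g$ the hypotheses hold for all but finitely many $p$, by level lowering and by \cite{Loe}. The corresponding result \cite[Theorem 10.3]{BK} assumes a Bloch--Kato bound, a conjectural lower bound for congruences, cyclicity of the Selmer group, and that $\rb_f$ and $\rb_g$ have deformation ring $\Oo$. It specifies a level structure at $N$ for the Siegel form, whereas we specify only the conductor.
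\end{rem}

\begin{rem}
There are similar examples in every even dimension $n\geq4$. Let $f$ and $g$ be eigenforms of level one and of different weights. Let $\Pi_1$ and $\Pi_2$ be odd symmetric powers of them, which exist by \cite{NT}, and suppose their Hodge--Tate weights are disjoint. The argument above verifies Assumption \ref{main} for all but finitely many $p$.
\end{rem}

\end{document}
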